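\documentclass[11pt]{article}
\usepackage{amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\Split}{\mathit{split}}
\newcommand{\Try}{\mathit{try}}
\newcommand{\Visit}{\mathit{visit}}
\newcommand{\Narrow}{\mathit{narrow}}

\begin{document}

\title{Directed Bottleneck Paths and Arborescences\\ in Linear Expected Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the \emph{bottleneck path} and \emph{bottleneck arborescence} problems in a directed graph with $n$ vertices and $m$ edges whose weights can only be compared. We give a Las Vegas algorithm that solves both in $O(m)$ expected time, which is optimal. This improves on the $O(m\log^* n)$ bound of Gabow and Tarjan [Journal of Algorithms 1988] and on the $O(m\beta(m,n))$ expected bound of Chechik et al.\ [STACS 2016].

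We then give a deterministic algorithm that makes $O(m)$ comparisons and runs in $O(m\,\alpha(m))$ time, where $\alpha$ is the inverse Ackermann function. Both algorithms extend to bottleneck strong connectivity and to weighted Horn formulas.

Our algorithms use the graph only through an incremental search that can be interrupted and undone. Among deterministic algorithms restricted to this operation and to median partitioning, we prove that the factor $\alpha(m)$ is necessary.
\end{abstract}

\section{Introduction}

The \emph{bottleneck path} problem takes a directed graph with weighted edges and two vertices $s$ and $t$, and asks for a path attaining
\[
\min_{P:\,s\to t}\ \max_{e\in P}\ w(e).
\]
With the order reversed, it is known as the widest path or maximum capacity path problem. The \emph{bottleneck arborescence} problem asks for a spanning tree directed away from $s$ whose heaviest edge is as light as possible. We write $n$ and $m$ for the numbers of vertices and edges, and assume $m\ge n-1$.

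Both problems have a long history. Camerini~\cite{Cam78} used median finding to compute bottleneck spanning trees in $O(m)$ time in undirected graphs and $O(m\log n)$ time in directed graphs. Dijkstra's algorithm with Fibonacci heaps~\cite{FT87} solves both directed problems in $O(m+n\log n)$ time. Gabow and Tarjan~\cite{GT88} obtained $O(m\log^* n)$ time, and Punnen~\cite{Pun96} extended their method to a general class of bottleneck problems. Chechik, Kaplan, Thorup, Zamir, and Zwick~\cite{CKTZZ16} later gave a randomized algorithm with expected time $O(m\beta(m,n))$, where $\beta(m,n)=\min\{k\ge1:\log^{(k)}n\le m/n\}$. On sparse graphs this bound is still $\Theta(n\log^* n)$. They also obtained linear time for integer weights on the word RAM. These are the best bounds we know of, and they leave open whether linear time is possible in the comparison model. (Computing the bottleneck values of \emph{all} vertices is a different problem; see Duan, Lyu, and Xie~\cite{DLX18}.)

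Gabow and Tarjan keep a set of candidates for the bottleneck edge. When $m/r$ candidates remain, they use multiselection to divide them into $2^r$ groups in $O(m)$ time. They then add the groups to the graph in order, extending a search from $s$, until the target is reached. The last group becomes the new candidate set. The weakness of this method is that the search through the last group must be discarded, and that search may cover most of the graph in each of the $\log^* n$ rounds.

\subsection{Our Results}

We solve both problems in $O(m)$ expected time in the comparison model (Theorem~\ref{thm:rand}). We also solve them deterministically in $O(m\,\alpha(m))$ time with $O(m)$ comparisons (Theorem~\ref{thm:det}). The deterministic bound is optimal among algorithms that use only our two basic operations (Theorem~\ref{thm:lower}). That lower bound does not apply to algorithms that inspect the graph in other ways, and we leave deterministic linear time open.

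Our approach comes from the online multiselection algorithm of Barbay, Gupta, Rao, and Sorenson~\cite{BGRS12}, a deferred data structure in the sense of Karp, Motwani, and Raghavan~\cite{KMR88}. That algorithm grows a tree of pivots only where a query requires it, so that the cost decreases geometrically along the path to a query. Since the queries are not known in advance, it sets its main parameter locally from the recursion depth.

We grow the same tree on the edge weights, and let the graph search generate the queries: a group is refined when the search through it exceeds a budget set by its depth. The new step is to choose the budgets so that the interrupted searches have small total cost. Cutting off a computation at a power of two, and choosing a scale at random, are familiar from restart strategies~\cite{LSZ93} and online algorithms~\cite{ABFR94}. Repeatedly squaring the number of groups is familiar from output-sensitive algorithms~\cite{Cha96}.

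\subsection{Preliminaries}

Weights are accessed only by pairwise comparisons, with ties broken by index. Comparisons and ordinary operations on $O(\log m)$-bit integers take unit time. Logarithms are to base two. A set can be partitioned at its median deterministically in linear time~\cite{BFPRT73}.

Let $f^{(r)}$ denote the $r$-fold iterate of $f$. For positive integers $k$ and $r$, define
\[
A_1(r)=2^r,\qquad A_{k+1}(r)=A_k^{(r)}(r),\qquad \alpha(M)=\min\{k: A_k(2)\ge M\}.
\]
The value $A_k(r)$ is increasing in $r$ and nondecreasing in $k$. Moreover, $A_k(r)>r$ and $A_k(2)\ge k$. We can compute $\alpha(M)$ in $O(M)$ time by abandoning an evaluation once a value reaches~$M$.

\section{A Simple Threshold Algorithm}
\label{sec:simple}

Let $T$ be the set of target vertices: $\{t\}$ for a path, and all vertices for an arborescence. We assume that $T\ne\{s\}$ and that all of $T$ is reachable from $s$. Rank the edges from lightest to heaviest, and let $R_i$ be the set of vertices reachable from $s$ by edges of rank at most $i$. The \emph{critical rank} $\rho$ is the least $i$ with $T\subseteq R_i$. Given the edge of rank $\rho$, one search over the edges of rank at most $\rho$ produces an optimal path or arborescence. Our task is therefore to find that edge.

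\textit{Groups.} The \emph{group} $G=(i,j]$ consists of the edges of ranks $i+1,\dots,j$. We keep all edges in one array, and each group in use occupies cells $i+1,\dots,j$ in arbitrary order. To \emph{bisect} a group is to partition it at its median. The operation $\Split(G,d)$ bisects $G$ recursively for $d$ levels, stopping at single edges. It takes $O(d|G|)$ time and returns, in order, parts of size at most $\lceil |G|/2^d\rceil$.

\textit{Work.} Define
\[
W(i)=\sum_{v\in R_i\setminus\{s\}}\bigl(1+\mathrm{outdeg}(v)\bigr).
\]
The \emph{work} of a group $G=(i,j]$ is $W(G)=W(j)-W(i)$. These numbers are not known in advance.

\textit{Attempts.} We maintain a \emph{position} $p<\rho$, initially $0$. The edges of rank at most $p$ are marked open, the vertices of $R_p$ are marked reached, and we store $W(p)$ and the number of reached targets. A group is \emph{next} if it has the form $(p,j]$.

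\begin{lemma}
\label{lem:try}
There is an operation $\Try(G,b)$ that takes a next group $G=(p,j]$ and an integer budget $b\ge0$, and behaves as follows. If $j<\rho$ and $W(G)\le b$, it \emph{succeeds} and moves the position to $j$. Otherwise it \emph{fails} and leaves the state unchanged. It compares no weights and takes $O(|G|+\min\{b,W(G)\})$ time.
\end{lemma}
\begin{proof}
Open the edges of $G$, and resume the graph search from those whose tails are reached. Before marking a new vertex $v$, add $1+\mathrm{outdeg}(v)$ to a counter that starts at zero, and stop if the counter exceeds $b$. Otherwise mark $v$ and queue its outgoing edges for scanning. Only open edges are followed.

An uninterrupted search marks exactly $R_j\setminus R_p$. Hence the search is stopped if and only if $W(G)>b$. If it is not stopped, the number of reached targets tells us whether $j<\rho$. On failure, we undo all changes using a log. Apart from the edges of $G$, we handle at most $\min\{b,W(G)\}$ marked vertices and scanned edges.
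\end{proof}

\textit{Halving.} Suppose that the next group $G$ contains $\rho$ and $|G|>1$. Bisect it, and try the lower half with a budget of at least $W(m)$. Keep the lower half on failure and the upper half on success. In both cases the group kept is next and contains $\rho$. Repeating this \emph{halving step} finds the critical edge with $O(m)$ comparisons, but in $O(m\log m)$ time.

\subsection{Terminology}

\paragraph{Threshold Problems.}
From now on we use only the following features. A \emph{threshold problem of size $M$} has $u$ items with comparable keys, an unknown critical rank $\rho\in\{1,\dots,u\}$, and an unknown nondecreasing integer function $W$ with $W(0)=0$. It provides the value $W(p)$ and an operation $\Try$ as in Lemma~\ref{lem:try}. The size $M$ is a known power of two with $M\ge\max\{u,W(u)\}$. The goal is to find the item of rank $\rho$. For our graph problems, $u=m$ and $W(u)\le m+n$, so we can take $M=O(m)$.

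\paragraph{Costs.}
A call to $\Try$ is an \emph{attempt}. Its \emph{cost} is the sum of its \emph{size term} $|G|$ and its \emph{work term} $\min\{b,W(G)\}$. A successful attempt \emph{passes} the items of $G$. Since the position never decreases, the passed groups are disjoint, which gives the following fact.

\begin{fact}
\label{fact:success}
In any execution, the work terms of the successful attempts sum to at most $M$.
\end{fact}

\paragraph{Pivot Tree.}
Bisecting the set of all items recursively defines the \emph{pivot tree}. Its nodes are groups, and it is determined by the input alone. The groups of depth $d$ are disjoint and have size at most $\max\{1,M/2^d\}$. We will build only a small part of this tree.

\section{A Lemma on Wasted Work}
\label{sec:random}

\textit{Budgets.} We make attempts only at depths $d=4,8,16,\dots$ of the pivot tree. For each such $d\le\log M$, draw $x_d$ uniformly from $\{1,\dots,d/4\}$ and set $b_d=M/2^{d/4+x_d}$. Thus $b_d$ is one of $d/4$ distinct powers of two, and
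\begin{equation}
\label{eq:budget}
M/2^{d/2}\ \le\ b_d\ \le\ M/2^{d/4+1}.
\end{equation}

\textit{Algorithm.} Split the set of all items for four levels, and call $\Visit(G,4)$ on each part $G$ in order. The procedure $\Visit(G,d)$ is as follows.
\begin{enumerate}
\item If $|G|=1$, call $\Try(G,M)$. On success, return. On failure, output the item of $G$ and halt the algorithm.
\item Otherwise call $\Try(G,b_d)$. On success, return.
\item On failure, call $\Split(G,d)$, and then call $\Visit(F,2d)$ on each part $F$ in order.
\end{enumerate}
In Step~2 we have $2\le|G|\le M/2^d$, so $b_d$ is defined.

\begin{lemma}
\label{lem:waste}
The expected sum of the budgets of all attempts that fail in Step~2 is at most $5M$.
\end{lemma}
\begin{proof}
Each group is visited at most once. An attempt on a next group $G$ of depth $d$ fails only if $G$ contains $\rho$ or $b_d<W(G)$.

At most one group of each depth contains $\rho$. By~\eqref{eq:budget}, the budgets of these groups sum to at most $\sum_d M/2^{d/4+1}\le M$.

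Now fix any group $G$ of depth $d$ in the pivot tree, visited or not. The number $W(G)$ does not depend on our random choices. The possible values of $b_d$ below $W(G)$ are distinct powers of two, so their sum is at most $2W(G)$. Each has probability $4/d$. Therefore
\[
\mathbf{E}\bigl[\,b_d\cdot\mathbf{1}[b_d<W(G)]\,\bigr]\ \le\ \frac{8\,W(G)}{d}.
\]
The groups of depth $d$ are disjoint, so their total work is at most $M$. Summing over all groups and depths gives at most $8M(1/4+1/8+1/16+\cdots)=4M$.
\end{proof}

\begin{theorem}[Linear Expected Time]
\label{thm:rand}
A threshold problem of size $M$ can be solved by a Las Vegas algorithm in $O(M)$ expected time. In particular, directed bottleneck paths and arborescences can be found in $O(m)$ expected time in the comparison model.
\end{theorem}
\begin{proof}
By induction on $|G|$, a call to $\Visit$ on a next group $G$ either passes all of $G$ or halts the algorithm. Since $\rho$ cannot be passed, the algorithm halts in Step~1. The budget $M$ is never exceeded, so the item it outputs has rank $\rho$.

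The initial split takes $O(M)$ time. The size term of an attempt on $G$ is charged to the split that produced $G$. The work terms of the successful attempts total at most $M$ by Fact~\ref{fact:success}, and that of the one failure in Step~1 is at most $M$.

It remains to count the work terms of failures in Step~2 and the splits that follow them. At depth $d$, the work term is at most $b_d$. The split takes $O(d|G|)$ time. Since $d\le2^{d/2}$ for $d\ge4$, inequality~\eqref{eq:budget} gives
\[
d\,|G|\ \le\ dM/2^d\ \le\ M/2^{d/2}\ \le\ b_d .
\]
Each such failure thus accounts for $O(b_d)$ time, and Lemma~\ref{lem:waste} completes the proof.
\end{proof}

The algorithm draws only the numbers $x_d$, so it needs $O((\log\log M)^2)$ random bits.

\section{Near-Linear Deterministic Time}
\label{sec:det}

Without randomness we obtain the following bound.

\begin{theorem}[Deterministic Threshold Search]
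\label{thm:det}
A threshold problem of size $M$ can be solved deterministically in $O(M\alpha(M))$ time with $O(M)$ comparisons. In particular, directed bottleneck paths and arborescences can be found deterministically in $O(m\,\alpha(m))$ time with $O(m)$ comparisons.
\end{theorem}

If the budgets of Section~\ref{sec:random} were fixed, an input could exceed them slightly at every depth. We instead let the budgets \emph{grow} geometrically as a group is refined, so that the last failure pays for the earlier ones. The refinement between two attempts is done by a recursive copy of the same method. We first describe the algorithm, then bound the size of the group it returns, and finally bound its cost.

\subsection{Algorithm Description}

Let $K=\alpha(M)$, let $q$ be the least power of two with $q\ge4K$, and put $\ell=\log q$ and $L=K\ell$.

A \emph{ceiling} is an integer $c\ge W(p)$. Let $\sigma(c)$ be the least rank $j$ such that $j=\rho$ or $W(j)>c$. Then $\sigma(c)>p$, the function $\sigma$ is nondecreasing, and $\sigma(M)=\rho$. To \emph{try $H$ under $c$} is to call $\Try(H,c-W(p))$. For a next group $H$, this fails exactly when $H$ contains $\sigma(c)$. Throughout, $p$ denotes the current position.

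The procedure $\Narrow_k(G,b,c)$ finds a small subgroup of $G$ containing $\sigma(c)$. Its \emph{allowance} $b\ge1$ is a power of two. A call is \emph{legal} if
\begin{itemize}
\item $W(p)\le c\le W(p)+b$,
\item $G$ is next and contains $\sigma(c)$, and
\item $|G|=1$ or $L|G|\le b$.
\end{itemize}
If $|G|=1$, the call returns $G$. Otherwise it sets $r=\lfloor b/(L|G|)\rfloor\ge1$ and performs $\Split(G,r\ell+1)$. It then repeats the following \emph{round}.
\begin{enumerate}
\item Let $F$ be the first part that is not completely passed, and let $H$ be the group of its unpassed items.
\item If $k>1$ and $|F|>1$, do the following for $i=1,\dots,r$.
  \begin{enumerate}
  \item Put $b_i=b/q^{\,r+1-i}$ and $c_i=\min\{c,\,W(p)+b_i\}$.
  \item Try $H$ under $c_i$. On success, end the round.
  \item On failure, replace $H$ by $\Narrow_{k-1}(H,b_i,c_i)$.
  \end{enumerate}
\item Try $H$ under $c$. On success, end the round. On failure, return $H$.
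\end{enumerate}
A recursive call rearranges only unpassed items within one part. All groups used above are therefore stored in their proper cells.

\subsection{Shrinking the Group}

\begin{lemma}
\label{lem:shrink}
A legal call $\Narrow_k(G,b,c)$ makes only legal calls and does not pass $\sigma(c)$. It returns a next group $H\subseteq G$ that contains $\sigma(c)$ and satisfies $|H|=1$ or $L\,A_k(r)\,|H|\le b$.
\end{lemma}
\begin{proof}
We use induction on $k$, and may assume $|G|>1$. Every part $F$ has size at most $\lceil|G|/(2q^r)\rceil$. If $|F|>1$, then $|G|>2q^r$, and so $|F|\le|G|/q^r$. In that case
\begin{equation}
\label{eq:part}
L\,r\,|F|\ \le\ b/q^r\ =\ b_1 .
\end{equation}
In particular, all $b_i$ used in Step~2 are integer powers of two.

We claim that at the start of iteration $i$ of Step~2, either $|H|=1$ or
\begin{equation}
\label{eq:chain}
L\,A_{k-1}^{(i-1)}(r)\,|H|\ \le\ b_i .
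\end{equation}
For $i=1$ this follows from~\eqref{eq:part}. Suppose it holds for $i$ and the attempt fails. Then $H$ contains $\sigma(c_i)$, so the recursive call is legal. If $|H|>1$, the parameter $\lfloor b_i/(L|H|)\rfloor$ of that call is at least $A_{k-1}^{(i-1)}(r)$. By induction on $k$, it returns a single item or a group $H'$ with $L\,A_{k-1}^{(i)}(r)\,|H'|\le b_i$. Since the $b_i$ increase, the claim follows.

If all $r$ iterations are completed, the same inequality shows that Step~3 is reached with $|H|=1$ or $L\,A_k(r)\,|H|\le b_r\le b$. If Step~2 is skipped, then either $|F|=1$, or $k=1$ and~\eqref{eq:part} gives $L\,2^r|H|\le b$.

All attempts and recursive calls use ceilings at most $c$. Hence $\sigma(c)$ is never passed, and $W(p)\le c$ throughout. A round that ends in success passes at least one item, and $G$ cannot be passed completely. Some round therefore fails in Step~3, and its group $H$ is next and contains~$\sigma(c)$.
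\end{proof}

\subsection{Searching and Partitioning Costs}

\begin{lemma}
\label{lem:allow}
In a legal call with allowance $b$, the allowances of the direct recursive calls sum to at most $(1+1/K)\,b$.
\end{lemma}
\begin{proof}
Consider a round that ends in success after making $h\ge1$ recursive calls. The last of these returns a group containing $\sigma(c_h)$, and the round then passes this group. Since $\rho$ cannot be passed, $W(\sigma(c_h))>c_h$. The position $p'$ at the end of the round thus satisfies $c_h<W(p')\le c$. It follows that $c_h\neq c$, so $c_h$ was set to $W(p)+b_h$. The round has therefore increased $W(p)$ by more than $b_h$. Its allowances sum to at most $b_h\,q/(q-1)$.

The whole call increases $W(p)$ by at most $b$. So the rounds that end in success contribute at most $bq/(q-1)$ in total. The final round contributes at most $b_1+\dots+b_r\le b/(q-1)$. Finally, $(q+1)/(q-1)\le1+1/K$ because $q-1\ge2K$.
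\end{proof}

\begin{lemma}
\label{lem:own}
Apart from its recursive calls and the work terms of its successful attempts, a legal call with allowance $b$ takes $O(b)$ time and makes $O(b/K)$ comparisons.
\end{lemma}
\begin{proof}
We may assume $|G|>1$. Only the split makes comparisons, and it takes $O(r\ell|G|)=O(b/K)$ time.

By~\eqref{eq:part}, a failure in iteration $i$ of Step~2 costs at most $|H|+b_i\le2b_i$. It is followed by a call with allowance $b_i$, so these failures cost $O(b)$ in total by Lemma~\ref{lem:allow}. The one failure in Step~3 costs at most $|G|+b\le2b$.

Consider the size term of the success that ends a round. If the round made a recursive call, this term is at most $b_1$, and Lemma~\ref{lem:allow} applies again. Otherwise the success finishes the part $F$. This happens at most once per part, for a total of at most $|G|\le b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
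Starting from all items, perform halving steps with budget $M$ until the remaining group $G$ satisfies $|G|=1$ or $2L|G|\le M$. At most $\lceil\log 2L\rceil=O(K)$ steps are needed. They take $O(KM)$ time and make $O(M)$ comparisons.

If $|G|>1$, call $\Narrow_K(G,M,M)$. This call is legal and has $r\ge2$, so $A_K(r)\ge M$. By Lemma~\ref{lem:shrink}, it returns a single item, whose rank is $\sigma(M)=\rho$.

By Lemma~\ref{lem:allow}, the allowances at recursion depth $j<K$ sum to at most $(1+1/K)^jM\le eM$. All allowances together sum to at most $eKM$. Lemma~\ref{lem:own} and Fact~\ref{fact:success} now give $O(KM)$ time and $O(M)$ comparisons.
\end{proof}

\section{A Lower Bound for Deterministic Threshold Search}

The gap between Theorems~\ref{thm:rand} and~\ref{thm:det} is inherent in the two operations they use. A \emph{boundary} is $0$, $u$, or an index at which some group has been bisected. A \emph{black-box algorithm} operates on groups whose two ends are boundaries. It may bisect such a group $G$ at cost $|G|$. If $G$ is next, it may call $\Try(G,b)$ at cost $|G|+\min\{b,W(G)\}$, and it learns the outcome and the new value of $W(p)$. It has no other access to the input, and all other computation is free. Both of our algorithms are of this kind.

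\begin{theorem}[Black-Box Lower Bound]
\label{thm:lower}
Every deterministic black-box algorithm has worst-case cost $\Omega(M\alpha(M))$ on threshold problems of size $M$.
\end{theorem}

We outline the argument here and give the full proof in Appendix~\ref{app:lower}. An adversary lets attempts on very small groups succeed. An algorithm that advances far in this way creates a set of boundaries with high entropy, and pays for it in bisections. Attempts on larger groups fail. The adversary assigns work to a definite rank only after the algorithm has paid for that work $\Omega(\alpha(M))$ times.

\section{Other Bottleneck Problems}

\begin{corollary}
In a strongly connected directed graph, a strongly connected spanning subgraph whose heaviest edge is as light as possible can be found in $O(m)$ expected time, or deterministically in $O(m\,\alpha(m))$ time.
\end{corollary}
\begin{proof}
Fix a vertex $s$. A spanning subgraph is strongly connected exactly when it contains an arborescence out of $s$ and one into $s$. Take the union of a bottleneck arborescence of each kind.
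\end{proof}

A definite Horn clause has the form $v_1\wedge\dots\wedge v_j\Rightarrow v$ with $j\ge0$. Its left side is its \emph{body}.

\begin{corollary}
Given weighted definite Horn clauses of total length $N$ and a variable derivable from them, a derivation whose heaviest clause is as light as possible can be found in $O(N)$ expected time, or deterministically in $O(N\alpha(N))$ time.
\end{corollary}
\begin{proof}
The items are the clauses. Let $R_i$ be the set of variables derivable from the $i$ lightest clauses, and let $\rho$ be the least $i$ for which $R_i$ contains the goal. Put $W(i)=\sum_{v\in R_i}(1+o_v)=O(N)$, where $o_v$ is the number of bodies containing $v$.

We implement $\Try$ by forward chaining~\cite{DG84}. Every clause, open or not, stores the number of underived variables in its body. An open clause with count zero derives its right side. Deriving a new variable $v$ updates $o_v$ counts, and we charge $1+o_v$ to the budget beforehand. We interrupt and undo as in Lemma~\ref{lem:try}. This gives a threshold problem of size $O(N)$. Once the critical clause is known, one more run of forward chaining produces the derivation.
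\end{proof}

\begin{thebibliography}{BFPRT73}

\bibitem[ABFR94]{ABFR94}
B.~Awerbuch, Y.~Bartal, A.~Fiat, and A.~Ros\'en.
Competitive non-preemptive call control.
In \emph{Proc.\ SODA}, 1994.

\bibitem[BFPRT73]{BFPRT73}
M.~Blum, R.~W. Floyd, V.~Pratt, R.~L. Rivest, and R.~E. Tarjan.
Time bounds for selection.
\emph{Journal of Computer and System Sciences}, 7(4), 1973.

\bibitem[BGRS12]{BGRS12}
J.~Barbay, A.~Gupta, S.~S. Rao, and J.~Sorenson.
Near-optimal online multiselection in internal and external memory.
arXiv preprint, 2012.

\bibitem[Cam78]{Cam78}
P.~M. Camerini.
The min-max spanning tree problem and some extensions.
\emph{Information Processing Letters}, 7(1), 1978.

\bibitem[Cha96]{Cha96}
T.~M. Chan.
Optimal output-sensitive convex hull algorithms in two and three dimensions.
\emph{Discrete \& Computational Geometry}, 16, 1996.

\bibitem[CKTZZ16]{CKTZZ16}
S.~Chechik, H.~Kaplan, M.~Thorup, O.~Zamir, and U.~Zwick.
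Bottleneck paths and trees and deterministic graphical games.
In \emph{Proc.\ STACS}, 2016.

\bibitem[DG84]{DG84}
W.~F. Dowling and J.~H. Gallier.
Linear-time algorithms for testing the satisfiability of propositional Horn formulae.
\emph{Journal of Logic Programming}, 1(3), 1984.

\bibitem[DLX18]{DLX18}
R.~Duan, K.~Lyu, and Y.~Xie.
Single-source bottleneck path algorithm faster than sorting for sparse graphs.
In \emph{Proc.\ ICALP}, 2018.

\bibitem[FT87]{FT87}
M.~L. Fredman and R.~E. Tarjan.
Fibonacci heaps and their uses in improved network optimization algorithms.
\emph{Journal of the ACM}, 34(3), 1987.

\bibitem[GT88]{GT88}
H.~N. Gabow and R.~E. Tarjan.
Algorithms for two bottleneck optimization problems.
\emph{Journal of Algorithms}, 9(3), 1988.

\bibitem[KMR88]{KMR88}
R.~M. Karp, R.~Motwani, and P.~Raghavan.
Deferred data structuring.
\emph{SIAM Journal on Computing}, 17(5), 1988.

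\bibitem[LSZ93]{LSZ93}
M.~Luby, A.~Sinclair, and D.~Zuckerman.
Optimal speedup of Las Vegas algorithms.
\emph{Information Processing Letters}, 47(4), 1993.

\bibitem[Pun96]{Pun96}
A.~P. Punnen.
A fast algorithm for a class of bottleneck problems.
\emph{Computing}, 56, 1996.

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:lower} (Black-Box Lower Bound)}
\label{app:lower}

Let $C$ be the largest power of two with $2C+3<\alpha(M)$. For large $M$ we have $C\ge4$ and $C=\Omega(\alpha(M))$. We construct an instance with $u=M$ on which the algorithm pays at least $CM/2$. Put $f(x)=2^{2^x}$.

\paragraph{The Adversary.}
The adversary fixes $W$ on each rank as that rank is passed. It keeps a number $y\ge W(p)$, initially $0$, and guarantees that $W(p+1)\ge y$.

It also keeps a stack of \emph{records} at heights $0,\dots,h$. Record $k$ has a \emph{scale} $x_k$, which is a power of two. Its \emph{window} consists of the $M/x_k$ ranks that followed the position when the record was created. For $k\ge1$, the record also has a \emph{unit} $\eta_k=M/f(x_{k-1})^2$ and a \emph{level} $c_k$, which is a multiple of $\eta_k$. Initially there is only record~$0$, with $x_0=C$. We show below that $f(x)^2\le M$ for every scale $x$, so all these quantities are integers.

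Given an attempt $\Try(G,b)$, let $z=\min\{W(p)+b,\,M\}$ and $x=f(x_h)$. The adversary applies the first rule that fits.
\begin{enumerate}
\item[(a)] If $z<y$, the attempt fails.
\item[(b)] If $|G|<M/x$, the attempt succeeds, and $W$ is set to $y$ on all ranks of $G$.
\item[(c)] Otherwise the attempt fails. Let $k$ be the least index in $\{1,\dots,h\}$ with $c_k\le z$. If there is none, let $k=h+1$ and call the attempt a \emph{push}. Delete all records at height $k$ or more. Create a record at height $k$ with scale $x$, whose level is the least multiple of $\eta_k$ greater than~$z$.
\end{enumerate}
Whenever the height reaches $C$, the adversary performs a \emph{release}. It takes the least $k\ge1$ with $c_k-\eta_k<c_C$, raises $y$ to $c_k$, and deletes all records at height $k$ or more.

Scales increase with height, so $\eta_k$ divides $\eta_{k-1}$. In rule~(c) with $k\ge2$, the level $c_{k-1}$ is a multiple of $\eta_k$ greater than $z$. Hence $c_1\ge c_2\ge\dots\ge c_h$ at all times. A new level exceeds $y$, so a release does increase $y$.

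Play stops as soon as one of the following happens:
\begin{enumerate}
\item[(i)] a release would raise $y$ to $M/2$ or more (this release is not carried out);
\item[(ii)] at least half of the window of some record on the stack has been passed;
\item[(iii)] the algorithm has performed $CM$ operations, or halts.
\end{enumerate}

\paragraph{Bounding the Scales.}
We claim that if a record at height $k$ has scale $x$, then it and all records created above it during its lifetime have scale at most $A_{2(C-k)+1}(x)$. This is clear for $k=C$. Assume it for $k$, write $j=2(C-k)+1$, and consider a record of scale $x\ge4$ at height $k-1$.

During its lifetime, the successive records at height $k$ have strictly increasing levels. Indeed, each is either replaced in rule~(c) by one of greater level, or deleted by a release that raises $y$ to its level. These levels are multiples of $\eta_k$ in $(0,M+\eta_k]$, so there are at most $f(x)^2+1$ such records. Each has a scale obtained by applying $f=A_1^{(2)}$ to an earlier scale, and the records above it exceed that scale by at most one application of $A_j$. Put $t=3(f(x)^2+1)$, so that $x\le t\le 2^{f(x)}\le A_2(x)$. All scales in question are at most
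\[
A_j^{(t)}(x)\ \le\ A_{j+1}(t)\ \le\ A_{j+1}^{(2)}(x)\ \le\ A_{j+2}(x),
\]
which proves the claim. Thus every scale $x$ is at most $A_{2C+1}(C)$, and
\[
f(x)^2\ \le\ A_2(x)\ \le\ A_{2C+2}(C)\ \le\ A_{2C+3}(2)\ <\ M.
\]

\paragraph{Consistency.}
While play continues, more than $M/(2x_k)$ ranks remain in the window of each record $k$. Also, $M/f(x_h)\le M/(4x_k)$. Therefore a new window lies inside all windows on the stack, including those about to be deleted. For the same reason, after any success, each window on the stack still has at least two unpassed ranks.

Consider an attempt on a group $G$ that is answered by rule~(c), with value $z$. Until $y$ exceeds $z$, the stack holds a record whose level exceeds $z$ and whose window lies in $G$. This is true just after the attempt. If rule~(c) deletes that record, the new record has a greater level and a nested window. If a release deletes it, then $y$ becomes greater than $z$.

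When play stops at position $p$, complete the instance by taking either $\rho=p+1$ or $\rho=p+2$. Set $W=M$ from rank $\rho$ onward, and in the second case set $W(p+1)=y$. Answers given by rules~(a) and~(b) are correct in both completions. For an attempt on $G=(i,j]$ answered by rule~(c), there are two cases.
\begin{itemize}
\item At some time $y$ exceeded $z$. When this first happened, $j$ had not been passed, so $W(j)>z$. Since $z<y<M$, we have $z=W(i)+b$, and the budget is exceeded.
\item The value $y$ never exceeded $z$. Then $G$ contains a window of the final stack, so $j\ge p+2\ge\rho$ and $W(j)=M$.
\end{itemize}
In both cases the attempt does fail, and its work term is $z-W(i)$. We call $(W(i),z]$ its \emph{work interval}.

The two completions have different critical ranks, so a correct algorithm cannot have halted. If it has performed $CM$ operations, it has paid at least $CM$. It remains to treat (i) and~(ii).

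\paragraph{Cost in Case (i).}
Consider a release with index $k$, including the last one, which is not carried out. We claim that $c_j-\eta_j\ge c_k-\eta_k$ for all $1\le j\le C$. For $j<k$, the choice of $k$ gives $c_j-\eta_j\ge c_C>c_k-\eta_k$. For $j\ge k$, we have $c_j\ge c_C>c_k-\eta_k$, and both $c_j$ and $c_k-\eta_k$ are multiples of $\eta_j$.

The attempt that created record $j$ had $z\ge c_j-\eta_j$, and its work interval starts at or below $y$. So the interval $(y,c_k]$ of the release, except for a piece of length at most $\eta_k$, lies in the work intervals of $C$ distinct attempts.

Charge the exceptional piece to the most recent push at height $k$. Record $k-1$ has not changed since that push, so the size term of the push is at least $M/f(x_{k-1})\ge C\eta_k$. The release lowers the height below $k$, so no push is charged twice.

The intervals of the releases are disjoint and have total length at least $M/2$. The work terms and size terms of the attempts therefore sum to at least $CM/2$.

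\paragraph{Cost in Case (ii).}
We use the gap entropy from the analysis of multiselection (see~\cite{BGRS12}). Let
\[
\mathcal{B}=\sum_i\Delta_i\log(M/\Delta_i),
\]
where the $\Delta_i$ are the distances between consecutive boundaries. Initially $\mathcal{B}=0$. A bisection of $G$ adds at most one boundary, inside a gap of length $\Delta\le|G|$, and this raises $\mathcal{B}$ by at most $\Delta$. Hence the bisections cost at least $\mathcal{B}$.

Suppose that half of the window of record $k$ has been passed. These $M/(2x_k)$ or more items were passed while the record was on the stack. By rule~(b), each lies in a gap shorter than $M/f(x_k)$. Since $x_k\ge C\ge4$, each contributes at least $\log f(x_k)=2^{x_k}\ge x_k^2\ge Cx_k$ to $\mathcal{B}$. Thus $\mathcal{B}\ge CM/2$, and the theorem follows. \qed

\end{document}
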